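# Fu's approximation conjecture is true in the plane and false in all higher dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Fu conjectured that every function with a gradient cycle is a limit of smooth functions whose gradient graphs have locally bounded volume. We prove this for functions of two variables and disprove it for every n ≥ 3. We also construct a compact set in ℝ³ and a Lipschitz domain in ℝ⁴ that have normal cycles, although every sequence of smooth or regular tubular neighbourhoods shrinking to them has total curvature tending to infinity.

## 1. Introduction

The curvature of a singular set is encoded by its normal cycle. The standard construction approximates the set by neighbourhoods of bounded total curvature, applies Morse theory to them, and passes to the limit. Commaret [C] supplies this Morse theory for tubular neighbourhoods of arbitrary compact sets, at regular values of the distance function. Does the construction reach everything that has a normal cycle? For functions, this question is a conjecture of Fu.

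Let $U\subset\mathbb R^n$ be open. A function $f\in W^{1,1}_{\rm loc}(U)$ is **Monge–Ampère** if there is a locally integral $n$-current $T$ in $U\times\mathbb R^n$, with coordinates $(x,p)$, such that:

- **(M1)** $\partial T=0$, and $T$ is Lagrangian, that is, it annihilates $\sum dx_i\wedge dp_i$;
- **(M2)** $\|T\|(K\times\mathbb R^n)<\infty$ for every compact $K\subset U$;
- **(M3)** $T(\phi\,dx_1\wedge\dots\wedge dx_n)=\int\phi(x,\nabla f(x))\,dx$ for all test functions $\phi$.

This current is unique [F1, J]. It is the *gradient cycle* $\mathbb D(f)$.

The function $f$ is **strongly approximable** if it is the $L^1_{\rm loc}$ limit of $C^2$ functions $f_j$ for which all minors of $D^2f_j$ are bounded in $L^1_{\rm loc}$. By Federer–Fleming compactness, such a function is Monge–Ampère.

**Conjecture (Fu [F3]; Fu–Scott [FS, §1.3]).** Every Monge–Ampère function is strongly approximable.

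### Previous results

Fu and Scott call this "a fundamental conjecture" and note that it holds for all known examples. These include convex functions, $W^{2,n}$ functions, and differences of convex functions (Pokorný–Rataj [PR]). In the plane, smooth and piecewise linear (PL) approximability with bounded mass are equivalent, by Brehm–Kühnel [BK] and Fu–Scott [FS].

For sets, Cohen-Steiner and Commaret [CC] recently proved that sets definable in an o-minimal structure are limits of smooth domains of bounded total curvature. They also proved that WDC sets are decreasing intersections of such domains, answering a question from [FPR]. I know of no earlier counterexample to the conjecture, and no earlier proof for $n=2$.

### New results

**Theorem A.** *For every $n\ge3$ there is a Lipschitz Monge–Ampère function on $\mathbb R^n$ that is not strongly approximable. For $n=3$ it can be chosen locally PL outside one point.*

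**Theorem B.** *For $U\subset\mathbb R^2$ open and $f\in W^{1,1}_{\rm loc}(U)$, the following are equivalent.*

1. *$f$ is Monge–Ampère.*
2. *$D^2f$ is a locally finite measure (so $f$ is continuous), and the upper integral $\int^* e_K(\xi)\,d\xi$ is finite for every compact $K\subset U$. Here $e_K(\xi)$ counts the strict local extrema of $f(x)-\xi\cdot x$ in $K$.*
3. *$f$ is strongly approximable.*

*The approximations can be chosen smooth and locally uniformly convergent.*

For $n=1$ mollification suffices. So **the conjecture holds exactly when $n\le2$**.

A *normal cycle* of a compact set $X\subset\mathbb R^d$ is a compactly supported Legendrian integral $(d-1)$-cycle in $\mathbb R^d\times S^{d-1}$ with the following property [F2, CC]. For almost every $(v,t)$, its slice at the normal $-v$ has total multiplicity $\chi(X\cap\{v\cdot x\le t\})$ over the half-space $\{v\cdot x\le t\}$.

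Following [C], a set is *complementary regular* if it is the offset of a compact set at a positive regular value of its distance function. Smooth compact domains are examples. Such a set $M$ has a unit normal bundle $\operatorname{Nor}(M)$, which is a Lipschitz manifold. Its volume is the total curvature of $M$.

**Theorem C.** *For every $d\ge3$ there is a contractible compact set $X\subset\mathbb R^d$ with a normal cycle such that*
$$\mathcal H^{d-1}(\operatorname{Nor}(M_j))\to\infty$$
*for every sequence of complementary regular sets $M_j\supset X$ converging to $X$ in Hausdorff distance. For $d=4$, $X$ can be chosen to be a Lipschitz domain.*

The counterexamples rest on one observation. A gradient or normal cycle records only the Euler characteristic of a critical point, so it ignores a point where two cells of consecutive dimensions are attached. A smooth approximation cannot ignore such a point. We produce infinitely many of them at finite total cost.

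Throughout, $\vee$ and $\wedge$ between functions mean maximum and minimum, $\mathbf M$ is mass, and $f_\xi(x)=f(x)-\xi\cdot x$.

## 2. Construction of the function

### Gradient cycles of PL functions

Let $g$ be a maximum of finitely many affine functions on $\mathbb R^3$. Then $\mathbb D(g)$ is the oriented graph of its subdifferential. It is a sum of products $\tau\times\partial g(\tau)$ over the open cells $\tau$ of $g$. The terms with $\dim\tau=0$ form the *vertex part*
$$\sum_x[\![x]\!]\times[\![\partial g(x)]\!].$$
The polytopes $\partial g(x)$ have the standard orientation and disjoint interiors.

For such functions $g_1,\dots,g_k$, put $g_I=\max_{i\in I}g_i$. Then
$$\mathbb D(\min_i g_i)=\sum_{I\ne\emptyset}(-1)^{|I|+1}\,\mathbb D(g_I).\tag{1}$$
Indeed, the right side satisfies (M1) and (M2). Near almost every point, some $g_i$ is the smallest. There the terms $I$ and $I\cup\{i\}$ cancel for all nonempty $I\not\ni i$, which gives (M3).

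### A saddle that reproduces itself

Let $\Theta\subset\mathbb R^3$ be a regular tetrahedron inscribed in the unit sphere. Let $a,b,c,d$ be the linear forms whose gradients are its vertices, in any order. Then $a+b+c+d=0$ and $\rho:=a\vee b\vee c\vee d\ge|x|/3$. Define
$$V_{abcd}=(a\vee b)\wedge(a\vee c\vee d),\qquad
W_{abcd}=\bigl(b\vee(a\wedge c\wedge d)\bigr)\wedge(a\vee c\vee d).$$

**Lemma 1.** *Let $0<\varepsilon\le\frac12$ and $0<r\le1$. There are a 2-Lipschitz PL function $G$ and a point $q$ with $0<|q|<r$ such that:*

- *(a) $G=V_{abcd}$ for $|x|\ge6r$;*
- *(b) $G=W_{abcd}$ near $0$;*
- *(c) $G(q+y)=G(q)+V_{bcad}(y)$ for small $y$;*
- *(d) $\mathbb D(G)-\mathbb D(V_{abcd})=([\![0]\!]-[\![q]\!])\times[\![\Theta]\!]+R$, where $\mathbf M(R)\le C(\varepsilon+r)$ and $C$ is absolute.*

*Proof.* First let $r=1$. Put $\sigma=\varepsilon\max(-1,\rho-2)$ and define the convex functions
$$g_1=a\vee b,\quad g_2=a\vee c\vee d,\quad g_3=(a+2\sigma)\vee b\vee c,\quad g_4=(a+\sigma)\vee b\vee d.$$
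Let $G=\min_i g_i$ and $q=\frac{3\varepsilon}4\nabla a$.

Where $\rho\ge2$ we have $g_3,g_4\ge g_1$, which gives (a).

Near $0$ we have $g_3=b\vee c$ and $g_4=b\vee d$, which gives (b).

At $q$ we have $a-\varepsilon=b=c=d$. So near $q$,
$$g_1=g_2=a>G,\qquad g_3=b\vee c,\qquad g_4=b\vee(a-\varepsilon)\vee d.$$
This gives (c).

For (d), apply (1). Each $g_I$ is a maximum of a bounded number of affine functions. Each of these has gradient within $2\varepsilon$ of a vertex of $\Theta$. There are three cases.

- If $|I|=1$, or $I=\{1,3\}$ or $\{1,4\}$, at most three vertices of $\Theta$ occur. All subgradients lie within $2\varepsilon$ of a triangle, so the vertex part has mass $O(\varepsilon)$.
- If $I=\{3,4\}$, then $\partial g_I(q)=\Theta$. This term has sign $-1$.
- For the other three pairs, the four triples and the full set, $g_I=\rho$ near $0$. So $\partial g_I(0)=\Theta$. Their signs add to $-3+4-1=0$.

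In the last two cases, the subdifferentials at the remaining vertices have disjoint interiors. They lie in the $2\varepsilon$-neighbourhood of $\Theta$, outside $\operatorname{int}\Theta$. Their total volume is therefore $O(\varepsilon)$.

Thus the vertex part of $\mathbb D(G)$ is $-[\![q]\!]\times[\![\Theta]\!]$, up to mass $O(\varepsilon)$. By (1), that of $\mathbb D(V_{abcd})$ is $-[\![0]\!]\times[\![\Theta]\!]$. The rest of $\mathbb D(G)-\mathbb D(V_{abcd})$ lies over $\{|x|\le6\}$, by (a) and uniqueness. It consists of boundedly many product cells of bounded size with $\dim\tau\ge1$.

For general $r$, replace $G$ by $rG(x/r)$ and $q$ by $rq$. This pushes the cycles forward by $(x,p)\mapsto(rx,p)$. The vertex error keeps its mass, and the other cells now have mass $O(r)$. ∎

### Iteration

Start with $f_0=V_{abcd}$, $w_0=0$, and the open unit ball $B_0$. Suppose that on an open ball $B_k$ centred at $w_k$,
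$$f_k(x)=f_k(w_k)+V(x-w_k),$$
for some ordering of the four forms.

Apply Lemma 1 with $\varepsilon_k=2^{-k-1}$ and $r_k\le2^{-k}$, where $7r_k$ is less than the radius of $B_k$. Replace $V$ by $G$ in $B_k$ to get $f_{k+1}$, and set $w_{k+1}=w_k+q$. By (c), the hypothesis holds again on a small ball $B_{k+1}$ about $w_{k+1}$. Choose it with radius at most $2^{-k-1}$ and with $\overline{B_{k+1}}\subset B_k\setminus\{w_k\}$.

The $w_k$ converge to a point $w_\infty$, and all these points are distinct. The $f_k$ converge uniformly to a 2-Lipschitz function $f$, with $f=f_k$ outside $B_k$. Near each $w_k$, the function $f$ is a translate of some $W_{abcd}$ plus a constant.

The formulas (d) telescope:
$$\mathbb D(f_k)=\mathbb D(f_0)+([\![w_0]\!]-[\![w_k]\!])\times[\![\Theta]\!]+\sum_{i<k}R_i,\qquad\sum_i\mathbf M(R_i)<\infty.\tag{2}$$
Hence $\mathbb D(f_k)$ converges weakly to a locally integral current, supported in $\{|p|\le2\}$, that satisfies (M1) and (M2). It satisfies (M3) because $\nabla f_k\to\nabla f$ almost everywhere. So **$f$ is Monge–Ampère**.

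## 3. Proof of Theorem A

We bound curvature from below by counting critical points, in the manner of Chern–Lashof and Kuiper. The semicontinuity of such counts is also used in [CC].

### Essential levels

Let $h$ be continuous on a compact set $P$, and write $P_t=\{h\le t\}$. Call $t$ an *essential level* if, for all small $\eta>0$, the inclusion
$$(P_t,P_{t-3\eta})\subset(P_{t+2\eta},P_{t-\eta})\tag{3}$$
is nonzero on $H_1$.

Suppose that $P$ is a finite simplicial complex, and that $h$ is affine on simplices and injective on vertices. Passing the level of a vertex attaches a cone over its lower link [BB, §2]. So that level is essential whenever the lower link is disconnected.

**Lemma 2.** *Let $Q$ be a closed cube with $w_\infty\in\operatorname{int}Q$. For almost every $\xi\in\Theta$, the function $f_\xi|_Q$ has infinitely many essential levels.*

*Proof.* Let $\xi\in\operatorname{int}\Theta$. The forms $a_\xi,b_\xi,c_\xi,d_\xi$ satisfy a linear relation with positive coefficients, and any three are independent. Therefore
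$$\{(W_{abcd})_\xi<0\}=\{b_\xi<0,\ a_\xi\wedge c_\xi\wedge d_\xi<0\}\ \cup\ \{a_\xi\vee c_\xi\vee d_\xi<0\}$$
is a union of two disjoint nonempty open cones. So the lower link of $f_\xi$ at each $w_k$ is disconnected.

For each $j$, triangulate $Q$ so that $f_j$ is affine on simplices. For almost every $\xi$, each $(f_j)_\xi$ is injective on the corresponding vertices, and the values $t_k=f_\xi(w_k)$, $k\le\infty$, are distinct.

Fix a finite $k$ with $w_k\in\operatorname{int}Q$. Since $t_k\ne t_\infty$, the sublevel sets of $f_\xi$ at levels near $t_k$ equal those of $(f_j)_\xi$ for large $j$. Hence $t_k$ is essential. ∎

### From $L^1$ convergence to uniform convergence

Let $u$ be continuous on an open subset of $\mathbb R^m$. Call a sequence of $C^2$ functions $u_j$ *admissible for $u$* if $u_j\to u$ in $L^1_{\rm loc}$ and the principal minors of $D^2u_j$ are bounded in $L^1_{\rm loc}$. Fubini's theorem and Fatou's lemma give:

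> (R) For almost every small translate of a given coordinate cube in the domain, some subsequence restricts to an admissible sequence near every face, within the affine span of that face.

The next argument follows the slicing idea of [F3].

**Lemma 3.** *Admissible sequences converge locally uniformly.*

*Proof.* Induct on $m$; the case $m=0$ is trivial. If the claim fails, then after passing to a subsequence and possibly changing signs, there are $\eta>0$ and $x_j\to x_0$ with $u_j(x_j)\ge u(x_0)+3\eta$. Let $M$ bound $\int|\det D^2u_j|$ on a fixed neighbourhood of $x_0$.

By (R) and induction, there are arbitrarily small cubes $Q$, with $x_0\in\operatorname{int}Q$, on whose boundary a subsequence converges uniformly. So for some $j$ we have $x_j\in Q$ and $u_j\le u(x_0)+2\eta$ on $\partial Q$.

Then $(u_j)_\xi$ has an interior maximum on $Q$ whenever $|\xi|<\eta/\operatorname{diam}Q$. The area formula gives $M\ge c_m(\eta/\operatorname{diam}Q)^m$, which is false for small $Q$. ∎

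### Conclusion

Suppose $u_j$ is admissible for $f$ near $w_\infty$. Choose a cube $Q$ around $w_\infty$ and a subsequence as in (R). By Lemma 3, $u_j\to f$ uniformly on $Q$.

Call $x\in Q$ critical for a function if it is critical for the restriction to the open face containing $x$. The interior and the vertices count as faces. Let $\nu_j(\xi)$ be the number of critical points of $(u_j)_\xi$. The area formula on each face $F$ gives
$$\int_\Theta\nu_j(\xi)\,d\xi\le C+C\sum_{\dim F\ge1}\int_F|\det D^2(u_j|_F)|\le C'.\tag{4}$$

Let $t$ be an essential level of $f_\xi|_Q$, let $\eta$ be small, and suppose $|u_j-f|\le\eta$ on $Q$. Then (3) factors through the pair
$$\bigl(\{(u_j)_\xi\le t+\eta\},\ \{(u_j)_\xi\le t-2\eta\}\bigr).$$
So this pair has nonzero homology. It follows that $(u_j)_\xi$ has a critical value in $[t-2\eta,t+\eta]$. Otherwise a descending vector field tangent to all faces would deformation retract one sublevel set onto the other.

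By Lemma 2, $\nu_j(\xi)\to\infty$ for almost every $\xi\in\Theta$. Fatou's lemma contradicts (4). This proves Theorem A for $n=3$.

For $n>3$, use $f(x_1,x_2,x_3)$. Its gradient cycle is the product of $\mathbb D(f)$ with the zero section over $\mathbb R^{n-3}$. By Fubini and Fatou, a strong approximation would have a subsequence restricting to an admissible sequence for $f$ near $w_\infty$ on some slice $\mathbb R^3\times\{y\}$. We have just excluded this. ∎

## 4. Proof of Theorem C

We use Fu's compactness method. Polyhedra have normal cycles $N(\cdot)$, which are additive in the indicator function. Suppose uniformly bounded polyhedra $X_k$ satisfy:

- **(N1)** $\sup_k\mathbf M(N(X_k))<\infty$;
- **(N2)** for almost every half-space $H$, $X_k\cap H\simeq X\cap H$ for all large $k$.

Then $X$ has a normal cycle. Indeed, a subsequence of $N(X_k)$ converges to a Legendrian integral cycle, with summable flat distances. Slice first by the normal and then by $v\cdot x$. The defining multiplicities converge for almost every $(v,t)$, and (N2) identifies their limit.

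### The example for $d\ge3$

In $\mathbb R^3\subset\mathbb R^d$, let $X_0=[-1,1]^2\times\{0\}$. For $k\ge1$ put
$$a_k=2^{-k}\bigl(-\tfrac32,(-2)^{-k},0\bigr),\quad b_k=2^{-k}\bigl(-\tfrac54,(-2)^{-k},2^{-k}\bigr),\quad c_k=(-2^{-k},0,0).$$
Let $P_k$ be the union of the triangles $[a_k,b_k,c_{k+1}]$ and $[c_k,b_k,c_{k+1}]$. This is a disc attached to $X_0$, like a pocket, along the boundary arc $a_kc_{k+1}c_k$. The pockets are disjoint, except that $P_k\cap P_{k+1}=\{c_{k+1}\}$. Set $X_k=X_0\cup P_1\cup\dots\cup P_k$ and $X=\bigcup_kX_k$.

Each pocket deformation retracts within itself onto its attaching arc, and the pockets shrink to the origin. So $X$ is compact, contractible and locally contractible. Also (N2) holds whenever $0\notin\partial H$.

To prove (N1), note that $X_k\setminus X_{k-1}$ consists of the vertex $b_k$, three open edges and two open triangles. An open simplex $\tau$ contributes $(-1)^{\dim\tau}$ to the slice at $-v$, at its highest vertex for $v\cdot x$ [Ba]. When $|v_1|>C2^{-k}$, the first coordinate determines the order of the four vertices. The contributions are then:

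| | $a_k$ | $b_k$ | $c_k$ | $c_{k+1}$ |
|---|---|---|---|---|
| $v_1>0$ | $0$ | $1-1$ | $-1$ | $-1+2$ |
| $v_1<0$ | $-1+1$ | $1-2+1$ | $0$ | $0$ |

The remaining directions contribute mass $O(2^{-k})$. So do the parts over edges and triangles. Hence, up to mass $O(2^{-k})$,
$$N(X_k)-N(X_{k-1})=([\![c_{k+1}]\!]-[\![c_k]\!])\times[\![\{n\in S^{d-1}:n_1<0\}]\!].$$
This telescopes and gives (N1).

Let $v_1>0$ and let $k$ be large. The pocket $P_k$ adds to the link of $c_k$ an arc from the direction of $b_k$ to that of $c_{k+1}$. The arc is attached to the rest of the link only at the second end. Since $b_k$ is lower than $c_k$ and $c_{k+1}$ is higher, the lower link is disconnected. As in Lemma 2, $v\cdot x$ has infinitely many essential levels on $X$ for almost every $v$ with $v_1>0$.

### The Lipschitz domain

Let $f$ be the function of §2, let $Q=[-2,2]^3$, and set
$$X=\{(x,s):x\in Q,\ f(x)\le s\le10\}.$$
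Define $X_k$ in the same way from $f_k$.

The normal cycle of the epigraph of $f_k$ is the image of $\mathbb D(f_k)$ under
$$(x,p)\mapsto\Bigl(x,\ f_k(x),\ \frac{(p,-1)}{\sqrt{1+|p|^2}}\Bigr).$$
This holds cell by cell for convex PL functions and extends by inclusion–exclusion. These maps are uniformly Lipschitz, and $X_k$ does not depend on $k$ near its sides and top. So (2) gives (N1). A vertical homeomorphism, supported in a neighbourhood shrinking to $(w_\infty,f(w_\infty))$, takes $X_k$ to $X$. This gives (N2).

Let $v$ be a positive multiple of $(-\xi,1)$, with $\xi\in\operatorname{int}\Theta$. The lower cone at $(w_k,f(w_k))$ is $\{(y,s):W(y)\le s<\xi\cdot y\}$. It projects onto $\{W_\xi<0\}$, so it is disconnected. Again there are infinitely many essential levels, for a set of directions of positive measure.

### The lower bound

In both examples $X$ is compact and locally contractible, so it is a retract of a neighbourhood [H, Theorem A.7]. Let $t$ be an essential level of $v\cdot x$, and let $\eta$ be small. For large $j$, the retraction moves points of $M_j$ by at most $2\eta$. Then (3) factors through
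$$\bigl(M_j\cap\{v\cdot x\le t\},\ M_j\cap\{v\cdot x\le t-3\eta\}\bigr).$$

Commaret's constant homotopy type theorem [C, §3.3] implies that this pair has zero homology unless some $(x,-v)\in\operatorname{Nor}(M_j)$ has $v\cdot x\in[t-3\eta,t]$. So the number of points of $\operatorname{Nor}(M_j)$ with normal $-v$ tends to infinity, for a set of $v$ of positive measure. The area formula and Fatou's lemma finish the proof. ∎

## 5. In the plane, the gradient cycle counts extrema

We prove (1)⇒(2) of Theorem B. Let $T=\mathbb D(f)$ and $\pi(x,p)=x$.

Test $\partial T=0$ on $\phi(x)h(p)\,dx_i$, where the functions $h$ are uniformly Lipschitz cutoffs of $p_j$. By (M2) and (M3), $D^2f$ is a locally finite measure. We use two facts about such functions in the plane. Both can be found in [BKK], where the second is credited to Dorronsoro.

- **(B1)** $f$ is continuous and maps $\mathcal H^1$-null sets to null sets.
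- **(B2)** At $\mathcal H^1$-almost every $x$, $f$ has differentials $p^+(x)$ and $p^-(x)$ relative to two complementary half-planes through $x$. These are the approximate limits of $\nabla f$ on the half-planes.

On almost every coordinate line, $\nabla f$ has locally bounded variation, with one-sided limits $p^\pm$ [AFP, Theorem 3.108].

We also use the decomposition of an integral 1-current into countably many simple Lipschitz curves, with mass and boundary mass additive [Fe, 4.2.25]. Unbounded support in $p$ causes no difficulty. A current of finite mass can be split at arbitrarily large values of $|p|$ where its slice vanishes.

**Lemma 4.** *For $\|T\|$-almost every $(x,p)$, every tangent vector $(v,v')$ of $T$ with $v\ne0$ satisfies*
$$f(x+sv+o(s))=f(x)+s\,p\cdot v+o(s)\qquad(s\to0).$$

*Proof.* By symmetry, consider only points where $dx_2\ne0$ on the tangent plane. Up to a null set, they are covered by countably many $C^1$ patches with coordinates $(u,x_2)$ in a rectangle. On each patch, $x_1=h(u,x_2)$ with $h$ Lipschitz.

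For each patch and each rational interval $I$ of values of $u$, let $\gamma(x_2)$ be the lower median of $h(\cdot,x_2)$ on $I$. This defines countably many Lipschitz functions $\gamma$. If a patch meets the fibre over $x$ in positive length, then $h(\cdot,x_2)=x_1$ on more than half of some $I$. So $x_1=\gamma(x_2)$ for some $\gamma$.

At almost every point of a patch with $x_1=\gamma(x_2)$, the tangent plane projects onto the line spanned by $\tau=(\gamma'(x_2),1)$. Where this plane is Lagrangian, its vertical line is $\{0\}\times\tau^\perp$.

By the coarea formula, it suffices to prove the claim almost everywhere on almost every slice $Z_c=\langle T,x_2,c\rangle$. Let $\Gamma_c$ be the graph of $\nabla f(\cdot,c)$, with its jumps filled by segments and with the appropriate orientation. By (M3), $Z_c-\Gamma_c$ is a cycle annihilating $dx_1$. It is therefore a sum of loops, each lying in one fibre.

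So outside countably many fibres, $Z_c$ is carried by points where $p=p^+=p^-$. There the claim follows from (B2).

In any remaining fibre, the restriction of $Z_c$ has boundary $\pm(\delta_{p^+}-\delta_{p^-})$. If it is nonzero, we showed above that it is tangent to a single direction $\tau^\perp$. It then contains no loops, so it is the segment $[p^-,p^+]$. On this segment $p\cdot\tau=p^+\cdot\tau=p^-\cdot\tau$, and $v$ is parallel to $\tau$. Again (B2) gives the claim. ∎

Now let $S_a=\langle T,p_1,a\rangle$. For almost every $a$, each curve $(x(s),p(s))$ in a decomposition of $S_a$ satisfies
$$f\circ x\ \text{ is Lipschitz},\qquad(f\circ x)'=p\cdot\dot x\quad\text{a.e.}\tag{5}$$
Indeed, Lemma 4 gives this derivative at almost every $s$ with $\dot x\ne0$. The map $x$ sends all other parameters to an $\mathcal H^1$-null set, whose image under $f$ is null by (B1). Hence
$$|f(x(s'))-f(x(s))|\le\int_s^{s'}|p\cdot\dot x|,$$
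and (5) follows.

By (M3) we also have
$$\pi_\#S_a=\pm\,\partial[\![\{\partial_1f>a\}]\!].\tag{6}$$

**Lemma 5.** *Let $Q\subset U$ be a closed coordinate square. Let $E\subset\mathbb R^2$ and $Y\subset\operatorname{int}Q$ be compact. Suppose that for each $\xi\in E$, all minimizers of $f_\xi|_Q$ lie in $Y$. Then*
$$|E|\le3\,\|T\|(Y\times\mathbb R^2).$$

*Proof.* Put $\lambda_\xi(x)=f_\xi(x)-\min_Qf_\xi$. For $x\in Q$ this is nonnegative and convex in $\xi$. For almost every $\xi$ the minimizer $y(\xi)$ is unique, and $\nabla_\xi\lambda_\xi(x)=y(\xi)-x$.

The compact sets
$$Y_t=\{x\in Q:\lambda_\xi(x)\le t\text{ for some }\xi\in E\}$$
decrease to a subset of $Y$ as $t\downarrow0$. Fix $t>0$ with $Y_t\subset\operatorname{int}Q$.

For almost every $a$, decompose $S_a$ into curves over a square slightly larger than $Q$. Each curve is closed or has its endpoints outside $Q\times\mathbb R^2$. Let $n(a,b)$ count the parameters at which these curves have $p_2=b$ and $x\in Y_t$.

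Fix a generic $\xi=(a,b)\in E$, and then a generic $c$. The curves meet $\{p_2=b\}$ finitely often, and they cross $\{x_2=c\}$ finitely often and transversally. Along them, define
$$q=\lambda_\xi(x)-(p_2-b)(x_2-c),\qquad
\Psi=(t-q)_+\bigl(1_{\{p_2>b\}}-1_{\{x_2>c\}}\bigr)1_Q(x).$$
By (5), $dq=-(x_2-c)\,dp_2$.

Where the difference of indicators is nonzero, $q\ge\lambda_\xi$. So $\Psi$ vanishes unless $x\in Q$ and $\lambda_\xi(x)<t$. In particular, its total increment along each curve is zero. We split the sum of these increments into three parts.

- The jumps at $p_2=b$ have total size at most $t\,n(a,b)$.
- The continuous part has size at most $\int_{Q\cap\{\lambda_\xi<t\}}|x_2-c|\,|dp_2|$, integrated along the curves.
- By (6), the jumps at $x_2=c$ add to $\pm\int_{\{\partial_1f>a\}}\partial_1\varphi(x_1,c)\,dx_1$, where $\varphi=(t-\lambda_\xi)_+1_Q$. In absolute value this is the total decrease of $\varphi(\cdot,c)$, so it is at least $\max\varphi(\cdot,c)$.

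Let $c\to y_2(\xi)$ through generic values. We obtain
$$t\le t\,n(a,b)+\int_{Q\cap\{\lambda_\xi<t\}}|\partial_b\lambda_\xi(x)|\,|dp_2|.$$
For each $x\in Q$, convexity gives $\int1_{\{\lambda_\xi<t\}}|\partial_b\lambda_\xi(x)|\,db\le2t$. Integrating the previous inequality over $E_a=\{b:(a,b)\in E\}$ therefore yields
$$|E_a|\le3\int_{Y_t}|dp_2|\le3\,\|S_a\|(Y_t\times\mathbb R^2).$$
Integrate in $a$ and let $t\downarrow0$. ∎

Let $K\subset\operatorname{int}K'$ be compact subsets of $U$. Take the half-open squares $q_i$ of a fine grid that meet $K$. Let $Q_i$ be the concentric closed squares of triple size. Let $E_i$ be the Borel set of $\xi$ for which $f_\xi|_{Q_i}$ has a unique minimizer, and this minimizer lies in $q_i$.

The minimizer is continuous on $E_i$. Applying Lemma 5 to compact subsets of $E_i$ gives $|E_i|\le3\|T\|(q_i\times\mathbb R^2)$.

The number of strict local minima of $f_\xi$ in $K$ is at most $\liminf\sum_i1_{E_i}(\xi)$, along any sequence of meshes tending to zero. Apply Fatou's lemma, and argue in the same way for $-f$:
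$$\int^*e_K(\xi)\,d\xi\le6\,\|T\|(K'\times\mathbb R^2).$$
This proves (1)⇒(2).

## 6. Smoothing in the plane

Since (3)⇒(1) is known, it remains to prove (2)⇒(3). Mollification controls the Hessian in $L^1$, but not its determinant. We correct it with an elliptic equation that removes excess positive determinant without increasing any $\int|\partial_{ee}u|$.

For a symmetric matrix $A$, let $\det_+A=\det A$ if $A$ is positive definite, and $0$ otherwise. Let $\mathbb T$ be a flat square torus.

**Proposition 6.** *Let $g,\psi^+,\psi^-\in C^\infty(\mathbb T)$ satisfy $|\psi^\pm-g|\le\varepsilon$, where $\varepsilon>0$. Put*
$$\mu=\det\nolimits_+(D^2\psi^+)+\det\nolimits_+(-D^2\psi^-).$$
*There is $u\in W^{2,2}(\mathbb T)$ such that:*

- *(a) $|u-g|\le3\varepsilon$;*
- *(b) $\det D^2u\le\mu+3\varepsilon|\Delta u|$ almost everywhere;*
- *(c) $\int|\partial_{ee}u|\le\int|\partial_{ee}g|$ for every unit vector $e$.*

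*Proof.* For a symmetric matrix $A$, write
$$m=\tfrac12\operatorname{tr}A,\qquad z=\bigl(\tfrac12(A_{11}-A_{22}),\,A_{12}\bigr).$$
The eigenvalues of $A$ are $m\pm|z|$. Set $R=\sqrt{|z|^2+\mu(x)}$ and
$$H(x,A)=\max(m-R,0)+\min(m+R,0).$$
Then $H>0$ exactly when $A>0$ and $\det A>\mu$. Likewise $H<0$ exactly when $A<0$ and $\det A>\mu$.

Choose $0<\delta\le1$ with $\delta|\Delta\psi^\pm|\le\varepsilon$. We solve
$$\mathcal N(u):=u-\delta\Delta u-H(x,D^2u)=g.\tag{7}$$

*Linear estimates.* Consider operators
$$Lv=v-\delta\Delta v-\operatorname{tr}(PD^2v),$$
where $P(x)\ge0$ is measurable and $\operatorname{tr}P\le2$. We claim that, uniformly in $P$,
$$\max v\le C\|(Lv)_+\|_2,\qquad\|v\|_{W^{2,2}}\le C\|Lv\|_2.\tag{8}$$

Suppose $M=\max v=v(x_0)>0$. Lift $v$ to the plane and put $w=v-M(|x-x_0|^2+8)/16$. Then $Lw\le Lv$, $w(x_0)=M/2$, and $w<0$ on $|x-x_0|=3$. Aleksandrov's maximum principle for $W^{2,2}$ functions [GT, Theorem 9.1] gives the first estimate.

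The second is the classical Bernstein–Talenti argument. For $A=D^2v$ we have
$$v-Lv=(2\delta+\operatorname{tr}P)\,m+\beta\cdot z,\qquad|\beta|\le\operatorname{tr}P.$$
So $|m|\le|v-Lv|/(2\delta)+|z|/(1+\delta)$. Since $\int\det D^2v=0$, we have $\|m\|_2=\|z\|_2$. Combining this with the first estimate for $\pm v$ gives the second.

*Existence.* Each summand of $H$ is a nondecreasing 1-Lipschitz function of $m\mp R$, and $R$ is 1-Lipschitz in $z$. Hence $\mathcal N(u)-\mathcal N(v)=L(u-v)$ for some $L$ as above. The same is true with $sH$ in place of $H$, for $0\le s\le1$.

At $s=0$ the map is a bijection $W^{2,2}\to L^2$. Whenever it is a bijection, (8) bounds the Lipschitz constant of its inverse. The contraction principle then extends bijectivity over an interval of $s$ of fixed length. So (7) has a solution. The same argument shows that every $L$ is bijective.

*Proof of (a).* We have $H(x,D^2\psi^+)\le0$, so $\mathcal N(\psi^++2\varepsilon)\ge g$. By (8), $u\le\psi^++2\varepsilon\le g+3\varepsilon$. The lower bound is symmetric.

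*Proof of (b).* Where $H(x,D^2u)\ne0$, it has the sign of $\Delta u$. So (7) and (a) give $|H|\le3\varepsilon$. Therefore
$$(\det D^2u-\mu)_+=(|m|-R)_+(|m|+R)\le|H|\,|\Delta u|\le3\varepsilon|\Delta u|.$$

*Proof of (c).* Where $H>0$ we have $H\le m-|z|\le\partial_{ee}u$, and symmetrically where $H<0$. So $H=\alpha\,\partial_{ee}u$ for a measurable $\alpha$ with $0\le\alpha\le1$. Put $L=1-\delta\Delta-\alpha\,\partial_{ee}$, so that $Lu=g$.

Solve $L\phi=\operatorname{sgn}\partial_{ee}u$. Applying (8) to $\pm\phi-1$ gives $|\phi|\le1$. The bilinear form $\int(\partial_{ee}u)L\phi$ is symmetric in $u$ and $\phi$: the term containing $\alpha$ visibly is, and the other two have constant coefficients. Hence
$$\int|\partial_{ee}u|=\int(\partial_{ee}u)L\phi=\int(\partial_{ee}\phi)\,g=\int\phi\,\partial_{ee}g\le\int|\partial_{ee}g|.\qquad∎$$

### Proof of (2)⇒(3)

Exhaust $U$ by compact sets with $K_i\subset\operatorname{int}K_{i+1}$. Fix $j$. Multiply $f$ by a compactly supported cutoff equal to $1$ near $K_{j+1}$, and regard the product $F$ as a function on a large torus. Then $F$ is continuous and $D^2F$ is a finite measure.

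*Barriers.* The inf-convolutions
$$F^s(x)=\min_y\Bigl(F(y)+\frac{|x-y|^2}{2s}\Bigr)$$
converge uniformly to $F$ as $s\downarrow0$. They satisfy $D^2F^s\le I/s$, so they are twice differentiable almost everywhere.

At such a point $x$, suppose $D^2F^s(x)>0$. Put $\xi=\nabla F^s(x)$. The minimum is attained at $y=x-s\xi$, and for small $h\ne0$,
$$F(y+h)-F(y)\ge F^s(x+h)-F^s(x)>\xi\cdot h.$$
So $y$ is a strict local minimum of $F_\xi$. Moreover $|x-y|=O(\sqrt s)$, and $(y,\xi)$ determines $x$. For small $s$ and $i\le j$, the area formula therefore bounds $\int_{K_i}\det_+D^2F^s$ by the integrated number of strict local minima in $K_{i+1}$.

The function $\det_+$ is continuous, and it is bounded on $\{A\le I/s\}$. By dominated convergence, a fine mollification $\psi^+$ of $F^s$ satisfies the same bound up to a small error. Construct $\psi^-$ in the same way from the sup-convolution. We get smooth functions $\psi^\pm$, arbitrarily close to $F$, with
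$$\int_{K_i}\mu\le\int^*e_{K_{i+1}}+1\qquad(i\le j).$$

*The approximations.* Let $g$ be a mollification of $F$, and apply Proposition 6 with $\varepsilon\to0$. The solutions $u$ converge uniformly to $F$, and $\int|\partial_{ee}u|\le|\partial_{ee}F|(\mathbb T)$. Lower semicontinuity on $\mathbb T\setminus K_i$ gives
$$\limsup\int_{K_i}|\partial_{ee}u|\le|\partial_{ee}f|(K_i)\qquad(i\le j).$$
Three directions $e$ control the whole Hessian. Mollifying a $W^{2,2}$ function changes its Hessian and Hessian determinant arbitrarily little in $L^1$. So there is a smooth $u_j$ with $|u_j-f|\le1/j$ on $K_j$ such that, for all $i\le j$,
$$\int_{K_i}|D^2u_j|\le C\,|D^2f|(K_i)+1,\qquad
\int_{K_i}(\det D^2u_j)_+\le\int^*e_{K_{i+1}}+2.$$

Finally, for a nonnegative test function $\zeta$, integration by parts gives
$$2\int\zeta\det D^2u_j=\int u_j\,\operatorname{tr}\bigl(\operatorname{cof}(D^2u_j)\,D^2\zeta\bigr).$$
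The right side is bounded in $j$. So the negative parts of the determinants are also bounded in $L^1_{\rm loc}$. This proves Theorem B. ∎

**Remark.** Fu and Scott also conjecture that every Monge–Ampère function is a limit of PL functions whose gradient cycles have locally bounded mass. Theorem B and [FS] prove this for $n=2$. Our results do not decide it for $n\ge3$. By (2), however, the function of Theorem A is such a limit. So the planar equivalence between PL and smooth approximability fails in every higher dimension.

## References

[AFP] L. Ambrosio, N. Fusco, D. Pallara, *Functions of Bounded Variation and Free Discontinuity Problems*, Oxford, 2000.

[Ba] T. Banchoff, Critical points and curvature for embedded polyhedra, *J. Differential Geom.* 1 (1967).

[BB] M. Bestvina, N. Brady, Morse theory and finiteness properties of groups, *Invent. Math.* 129 (1997).

[BK] U. Brehm, W. Kühnel, Smooth approximation of polyhedral surfaces regarding curvatures, *Geom. Dedicata* 12 (1982).

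[BKK] J. Bourgain, M. Korobkov, J. Kristensen, On the Morse–Sard property and level sets of Sobolev and BV functions, *Rev. Mat. Iberoam.* 29 (2013). See Corollary 2.2 and Lemma 3.2 of arXiv:1007.4408.

[C] A. Commaret, Generalized Morse theory for tubular neighborhoods, arXiv:2401.04034.

[CC] D. Cohen-Steiner, A. Commaret, Continuity of the normal cycle with respect to $C^0$-topologies, arXiv:2609.05732.

[Fe] H. Federer, *Geometric Measure Theory*, Springer, 1969.

[F1] J. H. G. Fu, Monge–Ampère functions I, *Indiana Univ. Math. J.* 38 (1989).

[F2] J. H. G. Fu, Curvature measures of subanalytic sets, *Amer. J. Math.* 116 (1994).

[F3] J. H. G. Fu, An extension of Alexandrov's theorem on second derivatives of convex functions, arXiv:0908.0278.

[FPR] J. H. G. Fu, D. Pokorný, J. Rataj, Kinematic formulas for sets defined by differences of convex functions, arXiv:1505.03388.

[FS] J. H. G. Fu, R. C. Scott, Piecewise linear approximation of smooth functions of two variables, arXiv:1305.2220.

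[GT] D. Gilbarg, N. Trudinger, *Elliptic Partial Differential Equations of Second Order*, 2nd ed., Springer, 1983.

[H] A. Hatcher, *Algebraic Topology*, Cambridge, 2002.

[J] R. L. Jerrard, Some rigidity results related to Monge–Ampère functions, *Canad. J. Math.* 62 (2010).

[PR] D. Pokorný, J. Rataj, Normal cycles and curvature measures of sets with d.c. boundary, arXiv:1209.2305.
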